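\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setenumerate[0]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
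\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bsig}{\bar{\sigma}}

\begin{document}

\title{Horospherical flows on torus bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove equidistribution with a polynomial error term for maximal horospherical flows on flat torus bundles with semisimple monodromy. In particular, we obtain an effective form of Ratner's theorem for these flows on quotients of $G\ltimes V$, where $G$ is any non-compact simple group and the representation $V$ need not be irreducible.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected non-compact simple linear Lie group, $\Gamma$ a lattice in $G$, and $\rho\colon\Gamma\to\GL_d(\Z)$ a representation. The group $G$ acts on the right on the flat torus bundle
\[
Y=\Gamma\backslash(G\times\T^d),\qquad \gamma\cdot(g,x)=(\gamma g,\rho(\gamma)x),
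\]
and preserves the natural probability measure. When $\rho$ extends to $G$, this is the homogeneous space $(\Gamma\ltimes\Z^d)\backslash(G\ltimes V)$, with $V=\R^d$.
Fix $a_t=\exp(tH)$, with $H$ in an open Weyl chamber, and let
\[
U=\{u\in G\mid a_tua_{-t}\to1\text{ as }t\to+\infty\}
\]
be the associated maximal horospherical subgroup. Let $B\subset U$ be the closed unit ball in exponential coordinates, and normalize the Haar measure so that $B$ has measure one. We are interested in the averages
\[
I_tF(y)=\int_BF(yua_t)\dd u,\qquad y\in Y.
\]

In the homogeneous case, their limits are described by the theorems of Ratner \cite{Ratner} and Shah \cite{Shah}. These theorems give no rate, and Margulis \cite{MargulisProblems} asked for effective versions. The case of $\SL_2(\R)\ltimes\R^2$ was settled by Str\"ombergsson \cite{Strombergsson}, see also Browning and Vinogradov \cite{BV}, and $\SL_2(\R)\ltimes(\R^2)^k$ was studied by Str\"ombergsson and Vishe \cite{SV}. These works rely on bounds for Kloosterman-type sums. Kim \cite{Kim} treated $\SL_n(\R)\ltimes\R^n$, for flows with two eigenvalues, by adapting the method of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}. More recently, following the approach of Lindenstrauss, Mohammadi and Wang \cite{LMW}, Lin \cite{Lin} proved a theorem for perfect groups which, for $G\ltimes V$, requires $V$ to be irreducible.

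To our knowledge, no rate was known for a general representation $V$, or for bundles that are not homogeneous. This article provides one. Our main tool is the theorem of He and de Saxc\'e \cite{HS} on semisimple random walks on the torus, which allows reducible actions, several Lyapunov exponents and compact factors.

\bigskip

We write $\norm g=\norm{\Ad g}$ for $g\in G$, and make the following assumption throughout.
\begin{enumerate}
\item[(H)] The Zariski closure of $\rho(\Gamma)$ is connected and semisimple, it fixes no non-zero vector, and $\norm{\rho(\gamma)}\ll\norm\gamma^{C}$ for some $C$.
\end{enumerate}
Connectedness is achieved by passing to a finite cover, and a fixed vector would make the action on $Y$ non-ergodic. Write $V=V_+\oplus V_0$, where $V_0$ is the sum of the irreducible submodules on which $\Gamma$ has bounded image, and $V_+$ is the sum of the others. We call $\rho$ \emph{homogeneous} if the action on $V_+$ extends to a continuous representation of $G$, still denoted by $\rho$. The growth condition in (H) is automatic if $\rho$ is homogeneous or if $\Gamma$ is cocompact.

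The obstructions to equidistribution are those found in \cite{HS}. For a non-zero row vector $m\in\Z^d$, set
\[
W_m=\{v\in V\mid \forall\gamma\in\Gamma,\ m\rho(\gamma)v=0\}.
\]
With $B_{V_0}(Q)$ the closed ball of radius $Q$ for an invariant norm on $V_0$, define
\[
Z(m,q,Q)=\tfrac1q\Z^d+W_m+B_{V_0}(Q)\mod\Z^d,
\qquad
Z_Q=\bigcup_{\substack{0<\norm m\leq Q\\ 1\leq q\leq Q}}Z(m,q,Q).
\]
The set $Z_Q$ is closed and $\Gamma$-invariant. It has measure zero: if we had $W_m+V_0=V$, the orbit of $m$ would be finite, contrary to (H).

Finally, fix a large integer $l$. For a smooth function $F$ on $Y$, let $\Scal(F)$ be the least $S$ such that $F$ and its derivatives of order at most $l$ along $G$ are bounded by $S$, and
\[
\abs{F(g,x)-F(g,x')}\leq S\norm g^l\,d(x,x')\quad\text{for all }g,x,x'.
\]
This is finite when $F$ has compact support. Here is the main result.

\begin{thm}[Effective equidistribution on homogeneous bundles]
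\label{thm:main}
Assume \textup{(H)}, and that $\rho$ is homogeneous. There exists $A\geq1$ such that for all $(g,x)\in G\times\T^d$, $R\geq2$ and $t\geq A\log(R\norm g)$, at least one of the following holds.
\begin{enumerate}
\item For every smooth $F$ on $Y$,
\[
\Bigl\lvert I_tF(g,x)-\int_YF\Bigr\rvert\leq AR^{-1}\Scal(F).
\]
\item There exists $v\in V_+$ such that $x-v\in Z_{R^A}$ and
\[
\forall u\in B,\quad\norm{\rho(gua_t)^{-1}v}\leq R^A.
\]
\end{enumerate}
\end{thm}

\begin{remark}
If the vectors $\rho(gua_t)^{-1}v$ are all small, then the whole translate lies close to the proper $G$-invariant closed set $\Gamma\backslash(G\times Z_{R^A})$. So (ii) is the natural obstruction, up to powers of $R$. For $V=\R^2$, $g=1$ and $a_t=\diag(e^{t/2},e^{-t/2})$, it says that $x$ is within $O(R^Ae^{-t/2})$ of a rational point with denominator at most $R^A$.
\end{remark}

\begin{example}[Several affine lattices]
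Let $\Gamma=\SL_n(\Z)$ act diagonally on $V=(\R^n)^k$. Up to replacing $Q$ by a power, $Z_Q$ consists of the points $(x_1,\dots,x_k)$ satisfying a relation $\sum_jm_jx_j=0$ in $\T^n$, with integers $m_j$ not all zero and bounded by $Q$. For $n\geq3$ and $k\geq2$, this is outside the scope of the works quoted above.
\end{example}

\begin{example}[Compact factors]
Let $\mathcal O$ be an order in a quaternion algebra over a totally real field other than $\Q$, split at exactly one real place. Its group $\Gamma$ of units of norm one is a cocompact lattice in $\SL_2(\R)$, and acts on $\mathcal O\simeq\Z^d$ by left multiplication. This representation is homogeneous, with $\dim V_+=4$ and $V_0\neq0$. The obstructions now include pieces of the irrational leaf $V_0$.
\end{example}

The theorem also applies to long orbits of $U$. Set $B_t=a_{-t}Ba_t$, and for $y=\Gamma(g,x)$ let $\hgt(y)=\min_{\gamma\in\Gamma}\norm{\gamma g}$. The average of $F$ over $yB_t$ equals $I_tF(ya_{-t})$. Choosing a representative of $ya_{-t}$ of minimal norm, we get the following statement. For $G=\SL_2(\R)$, it covers every orbit of the horocycle flow.

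\begin{coro}[Effective Ratner theorem]
Under the assumptions of Theorem~\ref{thm:main}, let $y=\Gamma(g,x)$, $R\geq2$ and $t\geq A\log(R\hgt(ya_{-t}))$. Either
\[
\Bigl\lvert\frac1{\abs{B_t}}\int_{B_t}F(yu)\dd u-\int_YF\Bigr\rvert\leq AR^{-1}\Scal(F)
\]
for every smooth $F$, or there exists $v\in V_+$ such that $x-v\in Z_{R^A}$ and $\norm{\rho(gu)^{-1}v}\leq R^A$ for all $u\in B_t$.
\end{coro}

Homogeneity is only used in the last step of the proof. Say that $x\in\T^d$ is \emph{Diophantine of exponent $D$} if $d(x,Z_Q)\gg_xQ^{-D}$ for all $Q\geq1$. For $D$ large, almost every point has this property.

\begin{thm}[Arbitrary semisimple monodromy]
\label{thm:flat}
Assume \textup{(H)}. For every $D>0$ there exists $c>0$ such that, for every $g\in G$, every $x$ Diophantine of exponent $D$, every smooth $F$ and every $t\geq0$,
\[
\Bigl\lvert I_tF(g,x)-\int_YF\Bigr\rvert\ll_{g,x}e^{-ct}\Scal(F).
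\]
\end{thm}

This applies, for instance, to the Zariski dense representations of cocompact Fuchsian groups into $\SL_3(\Z)$ constructed by Long, Reid and Thistlethwaite \cite{LRT}, which are not homogeneous.

\subsection{Outline of the proof}
Reducing the point $(gua_t,x)$ to a fundamental domain replaces $x$ by $\rho(\gamma)^{-1}x$, where $\gamma\in\Gamma$ depends on $u$ and $t$. We would like $\gamma$ to be a product of independent increments, so that \cite{HS} applies.

In Section~\ref{sec:walk} we construct a random walk on $\Gamma$ whose harmonic measure is the Lebesgue measure on the flag variety, and whose drift is parallel to $H$. It follows the expanding horosphere up to a distance $\eps t$. Discretizations of this kind go back to Furstenberg \cite{Furstenberg} and Lyons and Sullivan \cite{LS}; see \cite{ALSW} for recent work on their moments. Random walks were compared with expanding horospheres, in a different way, by B\'enard, He and Zhang \cite{BHZ}.

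The theorem of He and de Saxc\'e then controls the fibre coordinate, but says nothing about its correlation with the position in the base. In Section~\ref{sec:scale} we remove this difficulty by letting the flow run a little longer and taking a supremum over all possible positions in the base. The result is a function on $\T^d$ alone, which is small on average by mixing. This step combines Margulis' thickening with an $L^2$ argument in the spirit of Venkatesh \cite{Venkatesh}, and it yields Theorem~\ref{thm:flat}.

Section~\ref{sec:linearization} derives Theorem~\ref{thm:main}, using the linearization technique of Dani and Margulis \cite{DM} to bound the time spent near $Z_Q$.

\subsection{Concluding remarks}

\noindent\textit{Singular flows.}
In real rank one, every non-trivial diagonal flow is covered. In higher rank, we do not treat the case where $H$ lies on a wall, because a Zariski dense random walk always has a regular drift. In particular, our results do not contain Kim's theorem for $n\geq3$.

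\medskip

\noindent\textit{Exponents.}
The constants $A$ and $c$ ultimately come from the discretized sum-product theorem, and are not explicit. For the standard representation of $\SL_2$, the estimates of \cite{Strombergsson,SV} are more precise.

\subsection{Notation}
\begin{itemize}
\item Implied constants depend only on $G,\Gamma,\rho,H$ and $B$, unless otherwise stated. So does the letter $C$, whose value may change from line to line.
\item $K$ is a maximal compact subgroup of $G$ and $\mathfrak a\ni H$ a compatible Cartan subspace. Norms are chosen so that $\norm{g^{-1}}=\norm g$ and $\norm k=1$ for $k\in K$.
\item $P$ is the minimal parabolic subgroup opposite to $U$, and $N$ its unipotent radical. One has $\norm{a_{-t}pa_t}\ll\norm p$ for $p\in P$ and $t\geq0$.
\item $\nu$ is the $K$-invariant probability measure on $G/P$.
\item $\sigma\colon G\times G/P\to\mathfrak a$ is the Iwasawa cocycle: $gk\in K\exp(\sigma(g,kP))N$.
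\item $\abs{\Omega}$ is the Haar measure of a subset $\Omega\subset U$.
\end{itemize}

\section{A random walk following the horosphere}
\label{sec:walk}

The aim of this section is to model the expanding horosphere by a random walk on $\Gamma$. The representation $\rho$ plays no role here. For $g\in G$ and for a probability measure $\beta$ on $G$, set
\[
\bsig(g)=\int_{G/P}\sigma(g,\xi)\dd\nu(\xi),\qquad\bsig(\beta)=\int_G\bsig\dd\beta.
\]
If $\beta*\nu=\nu$, the cocycle relation gives
\begin{equation}
\label{eq:additive}
\int_G\bsig(gh)\dd\beta(h)=\bsig(g)+\bsig(\beta).
\end{equation}
This holds in particular when $\beta$ is bi-$K$-invariant.

\subsection{Discretization with prescribed drift}

\begin{prop}
\label{pr:discretization}
There exists a probability measure $\mu$ on $\Gamma$, with full support and a finite exponential moment, such that $\mu*\nu=\nu$ and $\bsig(\mu)=\ell H$ for some $\ell>0$.
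\end{prop}

\begin{proof}
\underline{First step: a walk on $G$ with the right drift.}\\
Call a probability measure on $G$ \emph{admissible} if it is bi-$K$-invariant and has a continuous compactly supported density which is positive at the identity. Fix one such measure $\beta_0$.

For $H'$ in the closed positive chamber, one has $\bsig(\exp H')=H'+O(1)$. Indeed, the difference $\sigma(\exp H',\xi)-H'$ is $O(1+\abs{\log r(\xi)})$, where $r(\xi)$ is the distance from $\xi$ to the complement of the open cell $UP$, and $\log r$ is $\nu$-integrable. So the admissible measure
\[
\beta_{H'}=\tfrac12\beta_0+\tfrac12\beta_0*\delta_{\exp H'}*\beta_0
\]
satisfies $\bsig(\beta_{H'})=\frac12H'+O(1)$. Take a simplex in the open chamber, with vertices $H_i$, containing $H$ in its interior. For large $T$, the point $\frac T2H$ lies in the convex hull of the vectors $\bsig(\beta_{TH_i})$. A convex combination of the $\beta_{TH_i}$ is therefore an admissible measure $\beta$ such that $\bsig(\beta)$ is a positive multiple of $H$. By \eqref{eq:additive}, the convolution powers of $\beta$ have the same properties.

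\smallskip
\noindent\underline{Second step: recurrence.}\\
By Eskin and Margulis \cite{EM}, after replacing $\beta$ by a power, there are a proper locally bounded function $f\geq1$ on $\Gamma\backslash G$ and a constant $b$ such that
\[
\int_Gf(yh)\dd\beta(h)\leq\tfrac12f(y)+b.
\]
If $\Gamma$ is cocompact, take $f=1$. After doubling $b$, the inequality also holds for all powers of $\beta$. Let $D\subset G$ be a compact neighbourhood of the identity whose image in $\Gamma\backslash G$ contains $\{f\leq4b\}$. Replacing $\beta$ by a further power, we may assume that its density is positive on $D^{-1}\operatorname{supp}\beta_0$. Then there is $\eps_0\in(0,\frac12)$ such that
\begin{equation}
\label{eq:minorization}
\forall g\in D,\quad\delta_g*\beta\geq2\eps_0\beta_0.
\end{equation}

\smallskip
\noindent\underline{Third step: stopping the walk.}\\
We run the right random walk $(S_k)$ with step $\beta$ and initial law $\beta_0$, using the splitting construction of Markov chain theory \cite[Chapter~5]{MT}. Whenever $S_k\in\Gamma D$, choose $\gamma$ uniformly among the finitely many elements of $\Gamma$ such that $S_k\in\gamma D$. With probability $\eps_0$, draw $S_{k+1}$ according to $\delta_\gamma*\beta_0$ and stop, setting $\tau=k+1$. Otherwise, draw $S_{k+1}$ according to
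\[
(1-\eps_0)^{-1}(\delta_{S_k}*\beta-\eps_0\,\delta_\gamma*\beta_0),
\]
which is a probability measure by \eqref{eq:minorization}. Given the past up to time $k$, the law of $S_{k+1}$ is $\delta_{S_k}*\beta$, and $\tau$ is a stopping time. By construction $S_\tau=\gamma h$, where $h$ has law $\beta_0$ and is independent of $\gamma$. Let $\mu$ be the law of $\gamma$.

Outside $\Gamma D$, one step of the walk multiplies the expectation of $f$ by at most $\frac34$. After an unsuccessful visit to $\Gamma D$, the value of $f$ is bounded. Hence the gaps between visits have uniform exponential tails. Each visit is successful with probability $\eps_0$, so $\tau$ has an exponential tail. Since $\norm\gamma\ll e^{C\tau}$, the measure $\mu$ has a finite exponential moment. It has full support: by \eqref{eq:minorization}, the walk reaches the interior of any given $\gamma D$ before stopping with positive probability.

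Finally, $(S_k)_*\nu$ is a bounded measure-valued martingale, so optional stopping gives $\nu=\mu*\beta_0*\nu=\mu*\nu$. By \eqref{eq:additive}, the sequence $\bsig(S_k)-k\bsig(\beta)$ is a martingale with bounded increments. Thus
\[
\bsig(\mu)+\bsig(\beta_0)=\Ebb[\bsig(S_\tau)]=\bsig(\beta_0)+\Ebb[\tau]\,\bsig(\beta),
\]
and $\bsig(\mu)$ is a positive multiple of $H$.
\end{proof}

\subsection{Tracking}
We fix $\mu$ and $\ell$ for the rest of the paper. By the Borel density theorem, $\mu$ is Zariski dense in $G$, and its Lyapunov vector is $\bsig(\mu)=\ell H$. The large deviation principle for the Iwasawa cocycle \cite[Chapter~13]{BQ} states that for every $\eps>0$ there is $c>0$ such that, uniformly in $\xi\in G/P$,
\begin{equation}
\label{eq:ld}
\mu^{*n}\bigl(\{w\mid\norm{\sigma(w,\xi)-n\ell H}>\eps n\}\bigr)\ll_\eps e^{-cn}.
\end{equation}

\begin{prop}
\label{pr:tracking}
For every $\eps>0$ there exists $c>0$ such that the following holds for all large $t$. Let $n=\lfloor t/\ell\rfloor$, and let $(w,\xi)$ have law $\mu^{*n}\otimes\nu$. With probability at least $1-e^{-ct}$, every $h\in G$ such that $hP=w\xi$ satisfies
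\[
\norm{w^{-1}ha_t}\leq e^{\eps t}\norm h.
\]
\end{prop}

\begin{proof}
Write $w=\gamma_n\cdots\gamma_1$, with independent increments of law $\mu$, and $\xi=k_0P$ with $k_0\in K$. Consider the Iwasawa decompositions
\[
\gamma_j\cdots\gamma_1k_0=k_j\exp(\sigma_j)z_j,\qquad k_j\in K,\ \sigma_j\in\mathfrak a,\ z_j\in N.
\]
Let $\eps'>0$ be small. Outside an event of exponentially small probability,
\begin{equation}
\label{eq:good}
\forall j\leq n,\quad\norm{\gamma_j}\leq e^{\eps'n}\quad\text{and}\quad\norm{\sigma_j-j\ell H}\leq\eps'n.
\end{equation}
The first bound follows from the exponential moment. So does the second when $j$ is at most a small multiple of $\eps'n$, and for larger $j$ it follows from \eqref{eq:ld}.

Assume \eqref{eq:good}. If $\omega_j\in N$ is the unipotent part of $\gamma_jk_{j-1}$, then $\norm{\omega_j}\ll\norm{\gamma_j}^C$ and
\[
z_j=\bigl(\exp(-\sigma_{j-1})\,\omega_j\exp(\sigma_{j-1})\bigr)z_{j-1}.
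\]
So $z_n$ is a product of $n$ elements of $N$, each of norm $O(e^{C\eps'n})$. Since $\Ad N$ is a unipotent triangular group, this gives $\norm{z_n}\ll(ne^{C\eps'n})^C$.

Now if $hP=w\xi=k_nP$, then $h=k_np$ with $p\in P$ and $\norm p=\norm h$. Therefore
\[
w^{-1}ha_t=k_0\,z_n^{-1}\exp(tH-\sigma_n)\,(a_{-t}pa_t).
\]
The norm of the right-hand side is $O(n^Ce^{C\eps'n}\norm h)$, and it suffices to take $\eps'$ small enough.
\end{proof}

\section{From the random walk to the flow}
\label{sec:scale}

In this section $\rho$ is any representation satisfying (H). We prove equidistribution at time $t$ under a Diophantine condition at a single scale.

\begin{prop}
\label{pr:scale}
There exists $\kappa>0$ with the following property. For every $\eta>0$ there is $c>0$ such that, for all $t$ large enough in terms of $\eta$, if
\[
\norm g\leq e^{ct}\quad\text{and}\quad d(x,Z_{e^{\eta t}})>e^{-\kappa t},
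\]
then $\abs{I_tF(g,x)-\int_YF}\leq e^{-ct}\Scal(F)$ for every smooth $F$.
\end{prop}

Theorem~\ref{thm:flat} follows at once, on taking $\eta<\kappa/D$. The arithmetic input is the following case of \cite[Theorem~1.1]{HS}.

\begin{thm}[He--de Saxc\'e]
\label{thm:HS}
Let $\mu'$ be a probability measure with a finite exponential moment whose support generates $\rho(\Gamma)$. There exist $C_0,\kappa_0>0$ such that the following holds. Let $x\in\T^d$, $m\in\Z^d\setminus\{0\}$, $\delta\in(0,\frac12)$ and $n\geq C_0\log(\norm m/\delta)$. If the Fourier coefficient of $\mu'^{*n}*\delta_x$ at $m$ has modulus at least $\delta$, then
\[
d(x,Z_Q)\leq e^{-\kappa_0n},\qquad\text{where }Q=(\norm m/\delta)^{C_0}.
\]
\end{thm}

The original statement measures the distance with a quasi-norm. To obtain the form above, apply it with $\lambda=\frac12$, note that the Zariski closure is connected, and absorb the component of the error along $V_0$ into the ball $B_{V_0}(Q)$.

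We shall also use an approximate semigroup relation. For $u'\in B$, the element $a_su'a_{-s}$ is exponentially close to the identity, so translating $B$ by it changes $B$ by a set of exponentially small measure. Hence, for some $c_0>0$ and all $s,t\geq0$,
\begin{equation}
\label{eq:semigroup}
I_{s+t}F(y)=\int_BI_tF(yua_s)\dd u+O(e^{-c_0s}\norm F_\infty).
\end{equation}

\subsection{A maximal inequality over the base}

Let $\pi$ be the representation of $G$ on $L^2(Y)$, and $\Ncal(F)$ the $L^2$-Sobolev norm of order $l$ along $G$. Thus $\Ncal(F)\ll\Scal(F)$.

\begin{lem}[Mixing]
\label{lm:mixing}
There exists $c_1>0$ such that for all $g\in G$ and all smooth real functions $F,F'$ on $Y$,
\[
\Bigl\lvert\langle\pi(g)F,F'\rangle-\int_YF\int_YF'\Bigr\rvert\ll\norm g^{-c_1}\Ncal(F)\Ncal(F').
\]
\end{lem}

\begin{proof}
One has $L^2_0(Y)=L^2_0(\Gamma\backslash G)\oplus\operatorname{Ind}_\Gamma^GL^2_0(\T^d)$. The first summand has no almost invariant vectors \cite{Bekka}. By Bekka and Guivarc'h \cite{BG}, neither does the representation of $\Gamma$ on $L^2_0(\T^d)$, unless $\Gamma$ acts through a virtually abelian group on a non-trivial quotient torus. This is excluded by (H). Given the gap on $L^2_0(\Gamma\backslash G)$, the absence of almost invariant vectors passes to the induced representation \cite[Proposition~III.1.11]{MargulisBook}. Since $G$ is simple, this implies exponential decay of smooth matrix coefficients \cite{KS}, \cite[\S3]{KM99}, provided $l$ is large enough.
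\end{proof}

\begin{lem}
\label{lm:maximal}
There exists $c_2>0$ such that the following holds. Let $F$ be real, with $\int_YF=0$ and $\Scal(F)\leq1$. For $t\geq0$ and $T\geq2$, the function
\[
\Phi(x)=\sup_{\norm z\leq T}\abs{I_tF(z,x)}
\]
on $\T^d$ is $O((Te^t)^C)$-Lipschitz, and $\int_{\T^d}\Phi\ll T^{-1}+T^Ce^{-c_2t}$.
\end{lem}

\begin{proof}
The Lipschitz bound is immediate from the definition of $\Scal$. Conjugation by $a_{-t}$ expands $U$ exponentially, so Lemma~\ref{lm:mixing} gives, for some $c_2>0$,
\begin{equation}
\label{eq:l2}
\norm{I_tF}_{L^2(Y)}^2\ll\int_B\int_B\norm{a_{-t}u^{-1}u'a_t}^{-c_1}\dd u\dd u'\ll e^{-2c_2t}.
\end{equation}

Let $h\in G$ lie at a small distance $r$ from the identity. For $u\in B$ we can write $hu=u'p$, where $p\in P$ is $O(r)$-close to the identity and the map $u\mapsto u'\in U$ is $O(r)$-close to the identity in the $C^1$ norm. The element $a_{-t}pa_t$ is still $O(r)$-close to the identity. Changing variables, we find, uniformly in $t$, $z$ and $x$,
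\[
I_tF(zh,x)=I_tF(z,x)+O(r).
\]
Averaging over $h$ in a ball of radius $r\asymp T^{-1}$ yields
\[
\Phi(x)^2\ll T^{-2}+T^{\dim G}\int_{\norm z\leq2T}\abs{I_tF(z,x)}^2\dd z.
\]
The projection of $\{\norm z\leq2T\}\times\T^d$ to $Y$ has multiplicity $O(T^C)$. Integrating over $x$ and using \eqref{eq:l2} concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:scale}}
We may assume that $F$ is real, $\int_YF=0$ and $\Scal(F)\leq1$. Let $\mu'$ be the image of $\mu$ under $\gamma\mapsto\rho(\gamma)^{-1}$. By (H), it has a finite exponential moment. Let $C_0,\kappa_0$ be given by Theorem~\ref{thm:HS}, and set $\kappa=\kappa_0/(3\ell)$.

We choose positive parameters $\eta_1,\eta_2,\eps,c$ in this order. The first is small in terms of $\eta$, and each of the others is small in terms of the preceding ones. Put
\[
t_2=\eta_2t,\quad t_1=t-t_2,\quad n=\lfloor t_1/\ell\rfloor,\quad\delta=e^{-\eta_1t},\quad T=e^{2\eps t},
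\]
and let $\Phi(x')=\sup_{\norm z\leq T}\abs{I_{t_2}F(z,x')}$. For large $t$, we have $n\geq t/(3\ell)$.

\smallskip
\noindent\underline{First step: reduction to the random walk.}\\
The map $u\mapsto guP$ is injective, and sends the Haar measure on $B$ to a measure bounded by $O(\norm g^C)\,\nu$. For $\zeta=guP$ with $u\in B$, write $h(\zeta)=gu$. By \eqref{eq:semigroup},
\[
\abs{I_tF(g,x)}\ll e^{-c_0t_1}+\norm g^C\int_{gBP}\bigl\lvert I_{t_2}F(h(\zeta)a_{t_1},x)\bigr\rvert\dd\nu(\zeta).
\]
Since $\nu$ is $\mu$-stationary, we may take $\zeta=w\xi$, where $(w,\xi)$ has law $\mu^{*n}\otimes\nu$. By $\Gamma$-invariance,
\[
I_{t_2}F(h(\zeta)a_{t_1},x)=I_{t_2}F\bigl(w^{-1}h(\zeta)a_{t_1},\rho(w)^{-1}x\bigr).
\]
We have $\norm{h(\zeta)}\ll e^{ct}\leq e^{\eps t/2}$. So Proposition~\ref{pr:tracking} shows that $\norm{w^{-1}h(\zeta)a_{t_1}}\leq T$, except on an event of probability at most $e^{-c(\eps)t}$, for some $c(\eps)>0$. As $\rho(w)^{-1}x$ has law $\theta=\mu'^{*n}*\delta_x$, we obtain
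\begin{equation}
\label{eq:reduction}
\abs{I_tF(g,x)}\ll e^{-c_0t_1}+\norm g^C\Bigl(\int_{\T^d}\Phi\dd\theta+e^{-c(\eps)t}\Bigr).
\end{equation}

\noindent\underline{Second step: equidistribution in the fibre.}\\
Take $\eta_1$ so small that $2C_0\eta_1\leq\min(\eta,\frac1{3\ell})$. If $0<\norm m\leq\delta^{-1}$, then
\[
C_0\log(\norm m/\delta)\leq n\quad\text{and}\quad(\norm m/\delta)^{C_0}\leq e^{\eta t}.
\]
Moreover $e^{-\kappa_0n}\leq e^{-\kappa t}$. By Theorem~\ref{thm:HS} and the assumption on $x$, it follows that $\abs{\hat\theta(m)}<\delta$ for all these $m$. We convolve $\Phi$ with a Fej\'er kernel of order $\delta^{-1/(d+1)}$ and apply Lemma~\ref{lm:maximal}, to get
\[
\int_{\T^d}\Phi\dd\theta\ll(Te^{t_2})^C\delta^{1/(d+2)}+T^{-1}+T^Ce^{-c_2t_2}.
\]
If $\eta_2$ is small in terms of $\eta_1$, and $\eps$ in terms of $\eta_2$, the right-hand side is $O(e^{-\eps t})$. We insert this in \eqref{eq:reduction}, and take $c$ small in terms of $\eps$ and $c(\eps)$. This proves the proposition.\qed

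\section{Linearization near invariant subsets}
\label{sec:linearization}

From now on $\rho$ is homogeneous. To prove Theorem~\ref{thm:main}, we apply Proposition~\ref{pr:scale} only during the last $O(\log R)$ units of time. We must then show that, when this final stage begins, most of the horosphere is neither high in the cusps nor close to $Z_Q$.

Choose a scalar product on $V$ such that $V_+\perp V_0$, the group $\rho(G)$ is self-adjoint on $V_+$, and $\Gamma$ acts isometrically on $V_0$. Let $E$ be the real algebra generated by $\rho(\Gamma)$; it is semisimple and defined over $\Q$. The projection $p_+$ onto $V_+$ is a central idempotent of $E$, so
\[
V=V_m\oplus(W_m\cap V_+)\oplus V_0,\qquad\text{where }V_m=V_+\cap W_m^\perp.
\]
This decomposition is orthogonal. It is also $\Gamma$-invariant, because $W_m\cap V_+$ is $G$-invariant by the Borel density theorem.

\subsection{Non-divergence and separation}

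\begin{lem}[Non-divergence]
\label{lm:cusp}
There exists $c_3>0$ such that for all $g\in G$, $s\geq0$ and $T\geq1$,
\[
\abs{\{u\in3B\mid\hgt(\Gamma gua_s)>T\}}\ll T^{-c_3}+\norm g^Ce^{-c_3s}.
\]
\end{lem}

\begin{proof}
The set $\{\hgt>T\}$ has measure $O(T^{-c})$ in $\Gamma\backslash G$, for some $c>0$ \cite[\S5]{KM99}. For $p$ in the unit ball of $P$, the heights of $\Gamma gua_s$ and $\Gamma gupa_s$ are comparable. So the quantity to be bounded is at most a constant times
\[
\int_G\chi(h)f(\Gamma gha_s)\dd h=\langle\pi(a_s)f,\chi_g\rangle.
\]
Here $\chi\in C_c^\infty(G)$ is a fixed non-negative function, $\chi_g(\Gamma h)=\sum_\gamma\chi(g^{-1}\gamma h)$, and $f$ is the convolution of the indicator function of $\{\hgt>T/C\}$ with a fixed bump function. We have $\int f\ll T^{-c}$, $\Ncal(f)\ll1$ and $\Ncal(\chi_g)\ll\norm g^C$, and Lemma~\ref{lm:mixing} applies.
\end{proof}

The next lemma is a Liouville inequality. It is needed because neither $V_+$ nor $V_0$ has to be rational.

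\begin{lem}[Separation]
\label{lm:separation}
Let $Q\geq2$, $0<\norm m\leq Q$ and $1\leq q\leq Q$. Every non-zero vector $v\in V_m$ belonging to $\frac1q\Z^d+W_m+B_{V_0}(2Q)$ satisfies $\norm v\geq Q^{-C}$.
\end{lem}

\begin{proof}
We may assume $\norm v\leq1$. Write $v=\lambda+w+b$, with $\lambda\in\frac1q\Z^d$, $w\in W_m$ and $b\in B_{V_0}(2Q)$. Fix a basis of $E$ made of elements of $\rho(\Gamma)$. Since $v\notin W_m$, there is an element $e$ of this basis such that $mev\neq0$. As $mE$ annihilates $W_m$, we have
\[
mev=mep_+v=mep_+\lambda.
\]
Being a central idempotent of $E$, the matrix $p_+$ has entries in a fixed number field, and each of its Galois conjugates $p_+'$ lies in $E\otimes\C$. So $mev$ is a non-zero algebraic number of bounded degree, with denominator $O(q)$. Its conjugates are the numbers
\[
mep_+'\lambda=mep_+'(v-b)=O(Q^2).
\]
Taking the norm to $\Q$ gives $\abs{mev}\gg Q^{-C}$. The lemma follows, since $\abs{mev}\ll Q\norm v$.
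\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\kappa$ be given by Proposition~\ref{pr:scale}. Fix $\eta>0$ small in terms of $\kappa$ and of the constants below, and let $c\in(0,\eta)$ be as in that proposition. Then take $A_1$ large in terms of $\eta$ and $c$, and $A$ large in terms of $A_1$. Set
\[
L=A_1\log R,\qquad s=t-L,\qquad Q=e^{\eta L}+1.
\]
We assume that (ii) fails, and prove (i). Let
\[
\Ccal=\{u\in3B\mid\hgt(\Gamma gua_s)>e^{cL}\}.
\]
Since $s\geq(A-A_1)\log(R\norm g)$, Lemma~\ref{lm:cusp} gives $\abs\Ccal\ll R^{-1}$. For $u\in3B\setminus\Ccal$, choose $\gamma_u\in\Gamma$ such that $h_u=\gamma_ugua_s$ has norm at most $e^{cL}$. Say that $u\in B\setminus\Ccal$ is \emph{bad} if
\[
d(\rho(\gamma_u)x,Z_{e^{\eta L}})\leq e^{-\kappa L}.
\]
If $u\in B\setminus\Ccal$ is not bad, Proposition~\ref{pr:scale} applies at time $L$ to $(h_u,\rho(\gamma_u)x)$, which represents the same point of $Y$ as $(gua_s,x)$. It gives
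\[
\Bigl\lvert I_LF(gua_s,x)-\int_YF\Bigr\rvert\leq e^{-cL}\Scal(F)\leq R^{-1}\Scal(F).
\]
In view of \eqref{eq:semigroup}, it remains to prove that the set of bad points has measure $O(R^{-1})$.

\smallskip
\noindent\underline{First step: linearization.}\\
For each of the $O(Q^{d+1})$ pairs $(m,q)$ with $0<\norm m\leq Q$ and $1\leq q\leq Q$, consider
\[
\Omega_{m,q}=\{v\in V_m\mid x-v\in Z(m,q,Q)\}.
\]
For $v\in\Omega_{m,q}$, let $f_v(u)=\norm{\rho(gua_s)^{-1}v}$. This is the norm of a polynomial map of bounded degree in the exponential coordinates of $u$. We claim that, for a suitable constant $C_1$, the radii
\[
r_0=e^{-C_1\eta L}\quad\text{and}\quad r_1=e^{(C_1\eta-\kappa)L}
\]
have the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $u$ is bad, then $f_v(u)\leq r_1$ for some $(m,q)$ and some $v\in\Omega_{m,q}$.
\item For fixed $(m,q)$ and $u\in3B\setminus\Ccal$, at most one $v\in\Omega_{m,q}$ has $f_v(u)<r_0$.
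\item For every $v\in\Omega_{m,q}$, one has $\max_Bf_v\geq r_0$.
\end{enumerate}

If $u$ is bad, then $\rho(\gamma_u)x$ differs from a point of some $Z(m,q,e^{\eta L})$ by a vector of norm at most $e^{-\kappa L}$. Let $v'$ be the component of this vector in $V_m$. The other two components can be absorbed in $Z(m,q,Q)$. This set is $\Gamma$-invariant, so $v=\rho(\gamma_u)^{-1}v'$ belongs to $\Omega_{m,q}$. Moreover $f_v(u)=\norm{\rho(h_u)^{-1}v'}\ll e^{(Cc-\kappa)L}$, which proves (a).

If $v\neq v'$ are in $\Omega_{m,q}$, then Lemma~\ref{lm:separation} applies to $\rho(\gamma_u)(v-v')$, by $\Gamma$-invariance. Hence
\[
f_v(u)+f_{v'}(u)\geq\norm{\rho(h_u)^{-1}\rho(\gamma_u)(v-v')}\gg e^{-CcL}Q^{-C},
\]
and (b) follows. In particular $\Omega_{m,q}$ is discrete.

Finally, if $f_v<r_0$ on $B$, then $\norm{\rho(gua_t)^{-1}v}\leq\norm{\rho(a_{-L})}\leq R^A$ for all $u\in B$. Since $Q\leq R^A$, this would give (ii). So (c) holds.

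\smallskip
\noindent\underline{Second step: a covering argument.}\\
We identify $U$ with its Lie algebra, and take $\eta$ so small that $r_1<r_0$. Let $\Ccal'$ be the set of $u\in B$ such that some Euclidean ball centred at $u$ has more than half of its measure in $\Ccal$. By the Hardy--Littlewood maximal inequality, $\abs{\Ccal'}\ll\abs\Ccal\ll R^{-1}$.

Fix $(m,q)$ and $v\in\Omega_{m,q}$, and let
\[
X_v=\{u\in B\setminus\Ccal'\mid f_v(u)\leq r_1\}.
\]
For $u\in X_v$, let $D_u$ be the largest open ball centred at $u$ on which $f_v<r_0$. By (c), its radius is at most $2$, so $D_u\subset3B$ and $\sup_{D_u}f_v=r_0$. The sublevel set estimate for polynomials \cite[\S3]{KM98} provides $\alpha>0$, depending only on the degree and the dimension, such that
\[
\abs{X_v\cap D_u}\ll(r_1/r_0)^\alpha\abs{D_u}\leq2(r_1/r_0)^\alpha\abs{D_u\setminus\Ccal}.
\]
The last inequality holds because $u\notin\Ccal'$. By the Besicovitch covering theorem, $X_v$ is covered by a subfamily of the balls $D_u$ with bounded overlap. Therefore
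\[
\abs{X_v}\ll(r_1/r_0)^\alpha\,\abs{\{u\in3B\setminus\Ccal\mid f_v(u)<r_0\}}.
\]
By (b), the sets on the right are disjoint as $v$ ranges over $\Omega_{m,q}$. Summing over $v$, then over $(m,q)$, and using (a), we find that the set of bad points has measure at most
\[
\abs{\Ccal'}+O\bigl(Q^{d+1}e^{\alpha(2C_1\eta-\kappa)L}\bigr).
\]
If $\eta$ is small enough, the second term is $O(e^{-\alpha\kappa L/2})$. This is $O(R^{-1})$ by the choice of $A_1$, which completes the proof.\qed

\end{document}
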